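\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\vol}{vol}

\title{Exceptional densities for Gabor frames with Hermite functions of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lattices of density $\delta>1$ over which some Hermite function fails to generate a Gabor frame. The known restrictions on $\delta$ become weaker as the order of the window grows. We prove one that does not depend on the order: if the lattice has algebraic shape, then $\delta=1+60/N$ for some $N\in\N$. The number $60$ is optimal. The conclusion holds for all lattices outside a countable set of shapes, which is empty under Grothendieck's period conjecture. The proof turns the failure of the frame property into a differential equation on an elliptic curve and reduces this equation modulo suitable primes.
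\end{abstract}

\maketitle

\section{Introduction and notation}

\subsection{Introduction}
The Gaussian generates a Gabor frame over every lattice of density greater than one. For the Hermite functions
\[
h_n(t)=c_n e^{\pi t^2}\frac{d^n}{dt^n}e^{-2\pi t^2},\qquad \|h_n\|_{L^2(\R)}=1,
\]
of positive order this is no longer true, and the basic problem is to locate the exceptions. Lyubarskii and Nes \cite{LN} found that odd windows fail at the densities $1+1/N$, $N\in\N$. Gr\"ochenig's frame set conjecture \cite{Gro14}, stated for rectangular lattices, predicted that no other density is exceptional, whatever the order. It was disproved for every $n\ge2$ in \cite{Lem17,HLV}.

The positive results depend on $n$. Gr\"ochenig and Lyubarskii \cite{GL} showed that density greater than $n+1$ suffices. Faulhuber, Shafkulovska and Zlotnikov reached the boundary of this safety region for square lattices and $n\ge4$ \cite{FSZ}. They later enlarged it to $ab\le n^{-2/3-\eta}$ for lattices $a\Z\times b\Z$ and large $n$ \cite{FSZ2}. The conjecture for $h_1$ was proved by Faulhuber and Petersen \cite{FP}, and for all lattices of rational density by Liehr, Shafkulovska and Taylor \cite{LST}. The work closest to ours is \cite{Lem26}, which extends the Wronskian method of \cite{FP}.

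\begin{theorem*}[Lemvig]
Let $ab<1$. If $ab$ is irrational, or if $ab=p/q$ in lowest terms and $q-p>n$, then $\G(h_n,a\Z\times b\Z)$ is a frame for $L^2(\R)$.
\end{theorem*}

Lemvig's theorem holds for every polynomial of degree $n$ times a Gaussian, and in this class it is sharp \cite{UZ}. It leaves each rational density open once $n$ is large. We show that, up to a question in transcendence theory, one sequence of densities contains the exceptions for all Hermite functions.

Identify $\R^2$ with $\C$. The \emph{shape} of a lattice $\Z\omega_1+\Z\omega_2$ is $\omega_2/\omega_1$. The lattice has \emph{complex multiplication} (CM) if its shape is quadratic over $\Q$. Besides the Weierstrass invariants $g_2,g_3$, a lattice has an invariant $s_2$ of weight two, recalled in Sec.~\ref{sec:theta}. We call a lattice \emph{anomalous} if it has no CM and yet $s_2,g_2,g_3$ are all algebraic after a rotation and dilation.

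Only countably many shapes can be anomalous. No algebraic shape is, because by Schneider's theorem $\tau$ and $j(\tau)$ are both algebraic only for quadratic $\tau$ (see \cite{Wal}).

\begin{theorem}[\textbf{Main result}]\label{thm:main}
Let $\Lambda\subset\R^2$ be a lattice of density $\delta>1$ which has algebraic shape or, more generally, is not anomalous. If
\[
\delta\notin\Big\{1+\frac{60}{N}\ \Big|\ N\in\N\Big\},
\]
then $\G(h_n,\Lambda)$ is a frame for $L^2(\R)$ for every $n\in\N_0$. The number $60$ cannot be replaced by a smaller positive integer.
\end{theorem}

For $\delta=q/p$ in lowest terms, the necessary condition $q-p\le n$ for failure is thus replaced by $q-p\mid 60$. For rectangular lattices with $a/b$ algebraic, all counterexamples to the frame set conjecture, of all orders, lie on the hyperbolas $ab=N/(N+60)$.

The theorem is unconditional as stated. Its extension to \emph{all} lattices is conditional on the non-existence of anomalous lattices, a question that goes back to Katz \cite[\S4.0]{Katz}. The periods and quasi-periods of an anomalous lattice would satisfy
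$(\eta_1-s_2\omega_1)\overline{\omega_2}=(\eta_2-s_2\omega_2)\overline{\omega_1}$,
a relation forbidden by Grothendieck's period conjecture.

Sec.~\ref{sec:pre} collects the tools, derives a differential equation from the failure of the frame property, and outlines the argument. The sufficiency part of Theorem~\ref{thm:main} is proved in Sec.~\ref{sec:proof} and the optimality of $60$ in Sec.~\ref{sec:hex}. Sec.~\ref{sec:limits} describes what remains open.

\subsection{Notation}
We follow \cite{Gro01}. For $\lambda=(x,\omega)$ put $\pi(\lambda)g(t)=e^{2\pi i\omega t}g(t-x)$. The system $\G(g,\Lambda)=\{\pi(\lambda)g\mid\lambda\in\Lambda\}$ is a frame if $\sum_\lambda|\langle f,\pi(\lambda)g\rangle|^2\asymp\|f\|^2$ on $L^2(\R)$. The density of $\Lambda$ is $\delta=\vol(\Lambda)^{-1}$, and its adjoint lattice is $\Lambda^\circ=\delta\Lambda$.

For $\alpha>0$ and $u\in\C$ the Fock translation is
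\[
W^\alpha_uf(z)=e^{-\alpha\bar u(z+u/2)}f(z+u).
\]
It preserves the norm $\sup_z|f(z)|e^{-\alpha|z|^2/2}$ and satisfies
\begin{equation}\label{eq:W}
W^\alpha_uW^\alpha_w=e^{\alpha(\bar uw-u\bar w)}W^\alpha_wW^\alpha_u,\qquad
W_u^{\alpha+\beta}(fg)=W_u^\alpha f\cdot W_u^\beta g .
\end{equation}
We write $[x^n]f$ for the $n$-th Taylor coefficient at $0$, and $f\doteq g$ for equality up to a nonzero constant factor. A bar denotes complex conjugation and a tilde denotes reduction with respect to a valuation.

\section{Preliminaries}\label{sec:pre}

\subsection{Results from Gabor analysis}
For $g\in M^1(\R)$, the system $\G(g,\Lambda)$ is a frame if and only if $c\mapsto\sum_{\lambda\in\Lambda^\circ}c_\lambda\pi(\lambda)g$ is injective on $\ell^\infty(\Lambda^\circ)$ \cite{Gro07}. The Bargmann transform maps $h_n$ to a multiple of $z^n$ and turns $\pi(\lambda)$ into a unimodular multiple of $W^\pi_{-\bar\lambda}$. This gives the following criterion.

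\begin{lemma}\label{lem:dual}
Let $\Gamma$ be the complex conjugate of $\Lambda^\circ$, so that $\vol(\Gamma)=\delta$. Then $\G(h_n,\Lambda)$ is not a frame if and only if $\sum_{\gamma\in\Gamma}c_\gamma W^\pi_\gamma z^n=0$ for some bounded $c\neq0$.
\end{lemma}

Note that $\Gamma$ has CM, or is anomalous, exactly when the same holds for $\Lambda$.

\subsection{Theta functions}\label{sec:theta}
Let $L\subset\C$ be a lattice with Weierstrass functions $\sigma_L,\zeta_L,\wp_L$, and put $\alpha_L=\pi/\vol(L)$. There is a unique number $s_2=s_2(L)$ for which
\[
E_L(z)=\zeta_L(z)-s_2z-\alpha_L\bar z
\]
is $L$-periodic. We set
\[
\theta_L(z)=e^{-s_2z^2/2}\sigma_L(z),\qquad P_L=-(\log\theta_L)''=\wp_L+s_2 ,
\]
and abbreviate $W_t^{\alpha_L}\theta_L$ to $W_t\theta_L$. For $\gamma\in L$ we have $W_\gamma\theta_L=\chi_L(\gamma)\theta_L$, where $\chi_L=1$ on $2L$ and $\chi_L=-1$ elsewhere.

Suppose that $y\ne0$ is entire and $|y(z)|e^{-p\alpha_L|z|^2/2}$ is $L$-periodic. Then $y$ has $p$ zeros $w_1,\dots,w_p$ modulo $L$, and Liouville's theorem gives
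\begin{equation}\label{eq:prod}
y\doteq\prod_{a=1}^pW_{-w_a}\theta_L .
\end{equation}
Applied to $y=\theta_{L'}$ with $L\subset L'$, this yields
\begin{equation}\label{eq:dist}
P_{L'}(z)=\sum_{t\in L'/L}P_L(z+t).
\end{equation}
If $\gamma L\subset L$ with $\gamma\notin\R$, the choice $L'=\gamma^{-1}L$ shows $(\gamma^2-|\gamma|^2)s_2=\sum_{t\ne0}\wp_L(t)$. Hence $s_2\in K(g_2,g_3)$ when $L$ has CM by the field $K$. We always scale a CM lattice so that $s_2,g_2,g_3$ are algebraic. The same then holds for all commensurable lattices.

\subsection{Reduction of CM curves}\label{sec:red}
Let $\ell$ be a prime. We fix a field isomorphism $\C\cong\C_\ell$ and obtain a valuation $v$ on $\C$ with $v(\ell)=1$, valuation ring $\cO$, maximal ideal $\fm$ and residue field $k$.

For a lattice $L$ with CM by $K$, the curve $X_L=\C/L$ has a model with good reduction $\tilde X_L$. It defines the Gauss valuation on $L$-elliptic functions. Let $T_L$ be a parameter of its formal group, regarded as a power series in the coordinate $x$ of $\C$, and put
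\[
R_L=\cO[[T_L]]\subset\C[[x]].
\]
Two lattices \emph{agree at $\ell$} if their intersection has index prime to $\ell$ in both. We use the following standard facts. For (R1) and (R2) see \cite{Sil}, and for (R3) see \cite[\S5]{Rub} and \cite{LT}.

\begin{enumerate}
\item[(R1)] If $L\subset L'$, then $R_{L'}\subset R_L$. Lattices that agree at $\ell$ give the same ring. A nonzero $L$-elliptic function has a constant multiple with nonzero reduction, and divisors commute with reduction. If no zero or pole reduces to the origin, this multiple is a unit of $R_L$.
\item[(R2)] If $\ell$ splits in $K$, then $\tilde X_L$ is ordinary. Otherwise it is supersingular. In that case a torsion point reduces to the origin if and only if its order is a power of $\ell$, and $\tilde R_{L'}=k[[T_L^{J}]]$, where $J$ is the $\ell$-part of $[L':L]$.
\item[(R3)] Let $\fp$ be the only prime of $K$ above $\ell$, and let $L$ agree at $\ell$ with an $\cO_K$-module. After scaling, $X_L$ has a good model with invariant differential $dx$ over a number field $H\supset K$ in which $v$ is unramified over $K$. A point $t$ with annihilator $\fp^a$ satisfies
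\[
v(T_L(t))=\frac{v(\fp)}{(\mathrm N\fp-1)\,\mathrm N\fp^{a-1}} .
\]
The inertia group of $v$ over $H$ fixes the torsion of order prime to $\ell$. It acts on the $\ell$-power torsion through the full unit group of $K_\fp$.
\end{enumerate}
The $\ell$-adic study of the functions $E_L$ and $\theta_L$ goes back to \cite{Katz,BK}.

\subsection{Auxiliary results and proof strategy}
We need two classical theorems. The first is from \cite{Schur}. For the second see \cite[Chap.~7]{Chu} and \cite{Wal}.

\begin{theorem*}[Schur]
For $n\ge4$, the nonzero roots of the Hermite polynomial $n!\,[x^n]e^{Xx-x^2/2}$ are conjugate over $\Q$.
\end{theorem*}

\begin{theorem*}[Chudnovsky]
Let $g_2(L),g_3(L)$ be algebraic, and let $\omega\ne0$ be a period with quasi-period $\eta$. If $u\notin L\cup\Q\omega$ and $\wp_L(u)$ is algebraic, then $\eta/\omega$ and $\zeta_L(u)-\eta u/\omega$ are algebraically independent.
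\end{theorem*}

The next result is the starting point of the proof.

\begin{proposition}\label{pro:ode}
Let $\delta>1$ and suppose that $\G(h_n,\Lambda)$ is not a frame. Put $\theta=\theta_\Gamma$ and $r=\delta-1$. Then $r=d/p$ with coprime $d,p\in\N$. For every sublattice $L\subset\Gamma$ of index $d$, the equation
\begin{equation}\label{eq:ode}
[x^n]\ \theta(w+x)\,y(w-rx)=0,\qquad w\in\C,
\end{equation}
has a solution $y$ of the form \eqref{eq:prod}. Moreover, there is a $d$-dimensional space $U$ of $d\Gamma$-elliptic functions such that $yU$ consists of solutions.
\end{proposition}

\begin{proof}
Pairing the relation in Lemma~\ref{lem:dual} with an entire function $G$, we obtain a bounded $c\ne0$ such that
\[
\sum_{\gamma\in\Gamma}c_\gamma\,[x^n]\,W_\gamma^\pi G=0\qquad\text{whenever }Ge^{-\pi|z|^2/2}\in L^1(\C).
\]
Let $\alpha=\alpha_\Gamma$ and $\beta=r\alpha$, so that $\alpha+\beta=\pi$. We take $G=W^\alpha_w\theta\cdot W^\beta_{-w/r}W_u^\beta1$. When $W_\gamma$ is moved past $W^\alpha_w$ and $W^\beta_{-w/r}$, the two commutators in \eqref{eq:W} cancel. So do the factors $e^{\mp\alpha\bar wx}$ of these translations. Therefore
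\[
[x^n]\ \theta(w+x)\,Y(x-w/r)=0,\qquad Y=\sum_\gamma c_\gamma\chi_\Gamma(\gamma)W^\beta_\gamma W^\beta_u1 .
\]
As a function of $u$,
\[
(W^\beta_{-u}Y)(0)=\sum_\gamma c_\gamma\chi_\Gamma(\gamma)e^{-\beta|\gamma|^2/2}e^{\beta(\bar\gamma u-\gamma\bar u)}
\]
is a nonzero Fourier series, so $Y\neq0$ for some $u$. Hence the space $V$ of entire solutions of \eqref{eq:ode} with $|y(w)|\le Ce^{\alpha|w|^2/(2r)}$ contains the nonzero function $Y(-w/r)$.

Since \eqref{eq:ode} is a linear differential equation of order $n$, we have $\dim V\le n$. By the quasi-periodicity of $\theta$, the isometries $W_\gamma^{\alpha/r}$, $\gamma\in\Gamma$, preserve $V$. For a basis of $\Gamma$ their commutator is $e^{\pm2\pi i/r}$, and taking determinants gives $r=d/p\in\Q$.

The operators with $\gamma\in L$ commute. A joint eigenvector $y$ has unimodular eigenvalues, and $\alpha/r=p\alpha_L$, so \eqref{eq:prod} applies. The translates $W^{\alpha/r}_\gamma y$, $\gamma\in\Gamma/L$, have distinct systems of eigenvalues on $L$, and these agree on $d\Gamma$. Let $U$ be spanned by their quotients by $y$.
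\end{proof}

Here $d=q-p$, and the inequality $d\le\dim V\le n$ recovers Lemvig's theorem for $h_n$. The left side of \eqref{eq:ode} is a weighted Hirota derivative, and for $n=2$ the equation is equivalent to Lam\'e's. It is invariant under rotations and dilations, so from now on we scale $\Gamma$ freely.

We also use an algebraic form of \eqref{eq:ode}. Put $P=P_\Gamma$ and $\xi=\theta'/\theta-r\,y'/y$. Expanding the logarithm of the product in \eqref{eq:ode}, we see that the equation is equivalent to
\begin{equation}\label{eq:ric}
B_n(\xi,\kappa_2,\dots,\kappa_n)=0,\qquad
\kappa_a=(-r)^{a-1}\xi^{(a-1)}-\bigl(1-(-r)^{a-1}\bigr)P^{(a-2)} .
\end{equation}
The Bell polynomial $B_n(\kappa_1,\dots,\kappa_n)=n!\,[x^n]\exp\sum_a\kappa_ax^a/a!$ has integer coefficients, and $\kappa_1^n$ is its only monomial of degree $n$. Consequently, \emph{$\xi$ is integral for every valuation for which $r$ and $P$ are integral and differentiation does not decrease values}. For $y$ as in Proposition~\ref{pro:ode}, the function $\xi$ is $L$-elliptic.

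\medskip
\textbf{Proof strategy.} We have to show $d\mid60$. A degeneration argument first proves that $d\ge4$ forces algebraic invariants, and hence CM. We then fix a prime $\ell\mid d$, for which $r$ is $\ell$-adically small. Split primes are excluded by reducing \eqref{eq:ric}. For the other primes we reduce the functional $[x^n]$ itself. Equation \eqref{eq:ode} forces the reduced functional to have order at least the $\ell$-part of $d$. On the other hand, $[x^n]$ is an eigenvector of all rotations. Combined with Galois conjugation, this bounds the order independently of $n$.

\section{Results}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Throughout this subsection $\delta>1$, the system $\G(h_n,\Lambda)$ is not a frame, and we use the notation of Proposition~\ref{pro:ode}.

\subsubsection{Lattices without complex multiplication}

\begin{proposition}\label{pro:alg}
If $d\ge4$, then $s_2,g_2,g_3$ are algebraic for a suitable multiple of $\Gamma$.
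\end{proposition}

\begin{proof}
Write $P'^2=4(P-e_1)(P-e_2)(P-e_3)$, where $e_1+e_2+e_3=3s_2$. If the claim fails, one of the numbers $e_a/(e_1-e_2)$ is transcendental. Choose a valuation of $\C$, trivial on $\Q$, for which it is not integral. After scaling $\Gamma$, all $e_a$ are integral, $\tilde e_1=\tilde e_2=:e$, and $(e,\tilde e_3)\ne(0,0)$.

Extend the valuation to $\C(P)$ by the Gauss valuation, and then to the field of $d\Gamma$-elliptic functions. The last extension is unramified, since the value group is divisible and the residue characteristic is zero. Hence $\partial=P'\,d/dP$ does not decrease values. It induces a nonzero derivation on the residue field, which is the function field of a curve, and
\[
(\partial\tilde P)^2=4(\tilde P-e)^2(\tilde P-\tilde e_3).
\]
The linear series $U$ specializes to a space $\tilde U$ of the same dimension $d$. For $0\ne F\in\tilde U$, the function $\xi_F=\tilde\xi-r\,\partial F/F$ solves the reduction of \eqref{eq:ric}.

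Take a point of the curve where $\tilde P=e$, with local parameter $t$. There $\partial=(c+O(t))\,t\,d/dt$, and $c=0$ exactly if $e=\tilde e_3$. So every $\xi_F$ is regular at this point, and its value is a root of
\[
A(X)=B_n(X,-(1+r)e,0,\dots,0).
\]
This is a rescaled Hermite polynomial if $e\ne0$, and $X^n$ if $e=0$.

Let $c\ne0$. The value of $\xi_F$ is $\tilde\xi(0)-rc\ord F$, and $\ord F$ takes $d\ge4$ values. Thus $e\ne0$, and the Hermite polynomial has four roots $x_1<\dots<x_4$ whose differences have rational ratios. One of $x_2,x_3$ is nonzero, and it is a proper convex combination of $x_1$ and $x_4$ with rational weights. By Schur's theorem it is conjugate to the largest root. The largest root is then a proper convex combination of two distinct roots, which is absurd.

Let $c=0$. Then $e\ne0$, so $A$ has simple roots, and $\partial$ raises the order in $t$. For nonconstant $F$, the function $g=\xi_F-\tilde\xi$ is nonzero and vanishes at $t=0$. The difference of the equations for $\xi_F$ and $\tilde\xi$ has the form $A'(\tilde\xi(0))\,g+O(tg)=0$. This is impossible as well.
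\end{proof}

For the rest of Sec.~\ref{sec:proof}, up to the final paragraph, $\Gamma$ has CM by $K$ and $\ell$ is a prime divisor of $d$.

\subsubsection{Split primes}

\begin{proposition}\label{pro:split}
The prime $\ell$ does not split in $K$.
\end{proposition}

\begin{proof}
Suppose that it splits. Scale $\Gamma$ so that $dx$ is the invariant differential of a good model. Let $\ell^{-a}\Gamma_a/\Gamma$ be the group of $\ell^a$-torsion points reducing to the origin. Then $\Gamma_a\subset\Gamma$ has index $\ell^a$ and is stable under the endomorphisms of $\Gamma$, and $\tilde X_{\Gamma_a}\to\tilde X_\Gamma$ is \'etale. Choose $L$ of index prime to $\ell$ in some $\Gamma_a$. On all these curves, $\partial=d/dw$ does not decrease the Gauss valuation.

We claim that $P$ is integral. Each $P_{\Gamma_a}$ is an integral Weierstrass coordinate plus a constant $b_a$. By \eqref{eq:dist}, $b_0-\ell^ab_a\in\cO$. Fix a non-real endomorphism $\gamma$ of $\Gamma$ of degree prime to $\ell$. Applying \eqref{eq:dist} to $\Gamma_a\subset\gamma^{-1}\Gamma_a$ gives $(\gamma^2-|\gamma|^2)b_a\in\cO$. Letting $a\to\infty$, we find $b_0\in\cO$. In the same way, $P_L$ is integral.

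It follows that $\xi$ is integral. Since $r\in\fm$, formula \eqref{eq:prod} gives
\[
\xi'+P=r\sum_aP_L(\cdot-w_a)\equiv0 .
\]
Thus $\tilde\kappa_a=\partial^{a-1}\tilde\xi$, and \eqref{eq:ric} reduces to $\nabla^n1=0$ with $\nabla=\partial+\tilde\xi$.

On an ordinary curve $\partial^\ell=c\,\partial$, where the Hasse invariant $c$ is nonzero. By Jacobson's formula,
\[
\nabla^\ell=c\nabla+\psi,\qquad \psi=\tilde\xi^\ell+\partial^{\ell-1}\tilde\xi-c\,\tilde\xi,\qquad\partial\psi=0 .
\]
So $\nabla$ is annihilated by a separable polynomial over the field $\ker\partial$, and $\nabla^n1=0$ implies $\nabla1=0$. This means $\tilde\xi=0$ and hence $\tilde P=0$, although $\tilde P$ has a double pole.
\end{proof}

\subsubsection{The remaining primes}
To apply Galois conjugation we need the multipliers of $y$ to be roots of unity. The following argument is a variant of the principle that unitary algebraic connections of rank one over real number fields are torsion, cf.\ \cite{BoKu}.

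\begin{lemma}\label{lem:tors}
The sum $u=w_1+\dots+w_p$ of the zeros of $y$ lies in $\Q L$.
\end{lemma}

\begin{proof}
Since $\cO_K$ is stable under conjugation, we may scale so that $\Q L=\Omega K$ with $\Omega\in\R$ and the invariants are algebraic. Assume $u\notin L$. The function $y/\theta_L^p$ is an $L$-elliptic function times $W_{-u}\theta_L/\theta_L$, and the latter has logarithmic derivative
\begin{equation}\label{eq:third}
\frac12\,\frac{\wp_L'(w)+\wp_L'(u)}{\wp_L(w)-\wp_L(u)}-E_L(u).
\end{equation}
Let an automorphism of $\C$ fixing all algebraic numbers act on $(\log(y/\theta_L^p))'$. It preserves \eqref{eq:ric} and integer residues. So the result equals $(\log(y_1/\theta_L^p))'$ for an entire solution $y_1$ of \eqref{eq:ode}. Distinct conjugates of \eqref{eq:third} give distinct multipliers of $y_1/\theta_L^p$, and hence linearly independent solutions. There are thus at most $n$ conjugates, and $\wp_L(u)$ and $E_L(u)$ are algebraic.

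The points with this property form, together with $\Q L$, a vector space over $\Q$ by the addition formulas. This space depends only on the commensurability class of $L$, because $E_{L'}-[L':L]E_L$ is an elliptic function with algebraic coefficients for $L\subset L'$. It is therefore stable under $K$ and under conjugation, and so it is spanned over $K$ by its real elements.

For real $u'$ and a real period $\omega$ we have $E_L(u')=\zeta_L(u')-\eta u'/\omega$. By Chudnovsky's theorem, all real elements lie in $\Q\omega$.
\end{proof}

Now let $\ell$ be inert or ramified. Write $d=Qm$, where $Q$ is a power of $\ell$ and $\ell\nmid m$. Choose lattices
\[
L\subset M\subset\Gamma,\qquad [\Gamma:M]=Q,\qquad[M:L]=m .
\]
Choose also $\Gamma_0\subset\Gamma$, of $\ell$-power index $J$, which agrees at $\ell$ with an $\cO_K$-module, and scale according to (R3). We put $\theta_0=\theta_{\Gamma_0}$ and $T_0=T_{\Gamma_0}$.

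The lattices $L/r$ and $M/Q$ agree at $\ell$, and $M/Q$ contains $\Gamma$ with index $Q$. By (R1) and (R2), there are parameters $T,T'$ with
\[
R:=R_\Gamma=\cO[[T]],\qquad R':=R_{L/r}=R_{M/Q}=\cO[[T']],\qquad
\tilde T=\tilde T_0^{\,J},\qquad \tilde T'=\tilde T^{\,Q}.
\]
We keep the letter $T$ for its reduction.

By Lemma~\ref{lem:tors}, $-u/p$ is a torsion point of $X_L$. Adding a point of order prime to $\ell$, we get a torsion point $t_1$ that does not reduce to the origin. With $\vartheta=W_{t_1}\theta_L$, the quotient $y/\vartheta^p$ is periodic under a lattice that agrees with $L$ at $\ell$. We define
\[
\Theta(x)=\frac{\theta(x)}{T}\,\vartheta(-rx)^p,\qquad \mu(f)=c_0\,[x^n]\,\Theta f\quad(f\in R).
\]
The functional $\mu$ is nonzero and depends only on $f$ modulo $T^{n+1}$. We choose $c_0$ so that $\mu(R)=\cO$. The \emph{order} of its reduction $\tilde\mu\colon k[[T]]\to k$ is
\[
\nu=\max\{a\mid\tilde\mu(T^a)\neq0\}.
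\]
Let $\tilde\omega$ be a nonzero invariant differential on $\tilde X_\Gamma$.

\begin{lemma}\label{lem:lower}
We have $\nu\ge Q$. If $\nu=Q$, then there is $c\in k^\times$ such that
\begin{equation}\label{eq:res}
\tilde\mu(Tg)=c\Res_0\bigl(T^{-Q}g\,\tilde\omega\bigr),\qquad g\in k[[T]].
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be such that its reduction on $\tilde X_L$ differs from those of $w_1,\dots,w_p$ and of the points of $\Gamma/L$. We factor $\theta(w+x)y(w-rx)=\Theta\cdot T\varphi_w\psi_w$ with
\[
\varphi_w(x)=\frac{\theta(w+x)\,\theta_M(w-Qx)}{\theta(x)\,\theta_M(Qx)},\qquad
\psi_w(x)=\frac{y(w-rx)\,\theta_M(Qx)}{\vartheta(-rx)^p\,\theta_M(w-Qx)} .
\]
Since $Q\alpha_M=\alpha_\Gamma$, the function $\varphi_w$ is $\Gamma$-elliptic. Its reduction has divisor
\[
Q\,(z)+(-Qz)-(Q+1)(0),
\]
where $z\in\tilde X_\Gamma$ is the reduction of $w/Q$. We normalize it by $\tilde\varphi_w=T^{-Q-1}+\cdots$.

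The function $\psi_w$ is periodic under a lattice that agrees with $M/Q$ at $\ell$. Its only zero or pole reducing to the origin is the simple zero at $0$. Hence $\psi_w\doteq T'(1+f(w)T'+\cdots)$, where the bracket lies in $R'$.

Assume $\nu\le Q$, and put $\lambda(g)=\tilde\mu(T^{Q+1}g)$. Then \eqref{eq:ode} reduces to
\begin{equation}\label{eq:lam}
\lambda(\tilde\varphi_w)=-\tilde\mu(T^Q)\,\tilde f(w).
\end{equation}
Let $\mathcal L_a$ be the space of functions on $\tilde X_\Gamma$ with a pole of order at most $a$ at $0$ and no other poles. The functions $\tilde\varphi_w$ span $\mathcal L_{Q+1}$. Indeed, all but finitely many $z$ occur, and adding a $(Q+1)$-torsion point to $z$ translates the divisor of zeros by this point. So the span contains an orbit of the theta group of level $Q+1$. This group acts irreducibly on $\mathcal L_{Q+1}$ because $\ell\nmid Q+1$ \cite[\S1]{Mum}.

If $\nu<Q$, then $\lambda$ vanishes on $\mathcal L_{Q+1}$ by \eqref{eq:lam}. But $T^{Q+1}\mathcal L_{Q+1}$ contains series of each order $0,\dots,Q-1$, in particular one of order $\nu$. This contradiction proves $\nu\ge Q$.

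Let $\nu=Q$. Normalize $TT'\varphi_w$ to have constant term $1$. Its coefficients are $M$-elliptic in $w$, and they are integral unless $w$ reduces to the origin of $X_M$. So the left side of \eqref{eq:lam} is a function on $\tilde X_M$ that is regular away from $0$.

On the other hand, let $\omega_M$ be the invariant differential of the good model of $X_M$. Logarithmic differentiation of $\psi_w/T'$ at $x=0$ shows that $f\omega_M$ is a unit multiple of $d\log(\theta_M^p/y^m)$ plus a holomorphic differential. Its poles on $X_L$ are simple with integral residues, so $\tilde f$ has at most simple poles.

As $\tilde X_L\to\tilde X_M$ is \'etale, $\lambda(\tilde\varphi_w)$ has at most one simple pole on $\tilde X_M$ and is therefore constant. Hence $\lambda$ vanishes on the differences $\tilde\varphi_w-\tilde\varphi_{w'}$, which span $\mathcal L_Q$. It also vanishes on $k[[T]]$, and $\lambda(T^{-1})\neq0$. Since $\mathcal L_Q+k[[T]]$ is the kernel of $g\mapsto\Res_0(g\tilde\omega)$ on $T^{-Q}k[[T]]$, formula \eqref{eq:res} follows.
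\end{proof}

We turn to rotations. Let $\eps\in K$ with $\eps\bar\eps=1$. It is a unit at $\fp$, since $\fp=\bar\fp$. The function
\[
u_0(x)=\frac{\theta_0(\eps x)}{\eps\,\theta_0(x)}
\]
is a unit of $R_{\Gamma_0}$, as the next proof shows. Let $i$ and $j$ be the orders in $T_0$ of the reductions of $u_0-1$ and of $T_0(\eps x)/T_0(x)-1$.

\begin{lemma}\label{lem:sym}
There are an automorphism $\phi$ of the formal group of $\tilde X_\Gamma$, series $A\in1+Tk[[T]]$ and $A'\in1+T^Qk[[T^Q]]$, and $c\in k^\times$, such that $\ord(A-1)=i$, $\ord(\phi/T-1)=j$, and
\begin{equation}\label{eq:sym}
\tilde\mu\Bigl(AA'\,\frac{T}{\phi}\,(f\circ\phi)\Bigr)=c\,\tilde\mu(f),\qquad f\in k[[T]].
\end{equation}
In particular, if $i<j$ and $Q\nmid i$, then $\nu<i$.
\end{lemma}

\begin{proof}
By (R3), some element $\rho$ of the inertia group acts on the $\ell$-power torsion of $X_{\Gamma_0}$ as $\eps$. We extend $\rho$ to $\C\cong\C_\ell$ by continuity and define
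\[
(Sf)(x)=f^\rho(\eps x),\qquad f\in\C[[x]].
\]
We have $\theta_0^\rho=\theta_0$, since $s_2(\Gamma_0)\in H$.

Let $\Sigma$ be commensurable with $\Gamma_0$ and let $t\in\Q\Sigma$. Choose $a\in\N$ with $a\Gamma_0\subset\Sigma$. A power of $W_t\theta_\Sigma/\theta_{a\Gamma_0}^{[\Sigma:a\Gamma_0]}$ is an elliptic function, determined up to a constant by its divisor of torsion points. The action of $\rho$ on this divisor gives
\[
S(W_t\theta_\Sigma)\doteq W_{t'}\theta_{\Sigma'},\qquad \Sigma'=\eps^{-1}\Sigma^\rho,\quad t'=\eps^{-1}t^\rho,
\]
where $\Sigma^\rho/a\Gamma_0=\rho(\Sigma/a\Gamma_0)$. By the choice of $\rho$, the lattices $\Sigma$ and $\Sigma'$ agree at $\ell$, and $t'-t$ has order prime to $\ell$ modulo $\Sigma$. They also have the same co-volume. Hence $SR_\Sigma=R_{\Sigma'}=R_\Sigma$, and $W_{t'}\theta_{\Sigma'}/W_t\theta_\Sigma$ is periodic under a lattice that agrees with $\Sigma$ at $\ell$. For $\ell=2$ we use here that $\chi_\Sigma=\chi_{\Sigma'}$ on $\Sigma\cap\Sigma'$.

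If $t=0$, or if $t$ does not reduce to the origin, this quotient has no zero or pole reducing to the origin. It is then a constant times a unit of $R_\Sigma$. In particular $u_0$ is a unit, and
\[
\frac{S\theta}{\theta}\doteq u_1\in1+TR,\qquad
\Bigl(\frac{S\vartheta}{\vartheta}\Bigr)(-rx)^p\doteq u_2\in1+T'R' .
\]
Now $[x^n]\,S(\Theta f)=\eps^n\rho([x^n]\,\Theta f)$. Therefore $\mu\bigl(u_1u_2(T/ST)\,Sf\bigr)$ is a constant multiple of $\rho(\mu(f))$. Both expressions map $R$ onto $\cO$, so the constant is a unit. Since $\rho$ acts trivially on $k$, the map $S$ reduces to substitution by an automorphism $\phi$ of the formal group. This proves \eqref{eq:sym} with $A=\tilde u_1$ and $A'=\tilde u_2$.

All zeros and poles of the $\Gamma_0$-elliptic function $(\theta/\theta_0^J)^2$ reduce to the origin, so its reduction is constant. It follows that $A=\tilde u_0^{\,J}$. Likewise, $\phi/T$ is the $J$-th power of the reduction of $T_0(\eps x)/T_0(x)$. As $J$ is a power of $\ell$ and $\tilde T=\tilde T_0^J$, the orders in $T$ are $i$ and $j$.

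Finally, let $i<j$ and $Q\nmid i$. Then $AA'=1+c'T^{i'}+\cdots$ with $c'\ne0$ and $1\le i'\le i$. The operator in \eqref{eq:sym} maps $T^a$ to $T^a+c'T^{a+i'}+\cdots$. The choice $a=\nu$ gives $c=1$. If $\nu\ge i'$, the choice $a=\nu-i'$ gives $\tilde\mu(T^\nu)=0$, which is false.
\end{proof}

\begin{proposition}\label{pro:ss}
We have $Q\in\{2,3,4,5\}$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the discriminant of $K$. We first take
\[
\eps=\frac{1+b\sqrt\Delta}{1-b\sqrt\Delta},
\]
with $b\in\{1,\ell\}$ as in the table below. Then $j+1$ is the $\ell$-part of the norm of $\eps-1$.

To bound $i$, choose $\gamma\in\Gamma_0$ such that $\gamma\cO_K$ agrees with $\Gamma_0$ at $\ell$, and put $t=\gamma/(\eps-1)$. After multiplying $\gamma$ by an integer prime to $\ell$, the point $t$ has $\ell$-power order modulo the periods of $u_0$. It thus lies in the formal group, and (R3) gives $v(T_0(t))$.

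We have $\eps t=t+\gamma$ and $t+\gamma/2=\gamma/(2b\sqrt\Delta)$. Also $\vol(\Gamma_0)=c|\gamma|^2\sqrt{|\Delta|}/2$ with $c\in\Q$ and $v(c)=0$. Quasi-periodicity gives
\[
\eps\,u_0(t)=\pm e^{\alpha_{\Gamma_0}\bar\gamma(t+\gamma/2)}=\pm e^{\pi i/(cb\Delta)} .
\]
This root of unity is congruent to $1$ modulo $\fm$, so its order is the $\ell$-part of $2b\Delta$. Since $\eps\equiv1\bmod\fp$, we obtain the values of $v(u_0(t)-1)$ in the table. All of them are smaller than $v(\fp)$.

The coefficients of $u_0$ lie in $H$, which is unramified over $K$ at $v$. Hence
\[
v(u_0(t)-1)\ge\min\{v(\fp),\,i\,v(T_0(t))\},
\]
and this gives the last column.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|c|c|c}
 & b & j & v(T_0(t)) & v(u_0(t)-1) & i\le\\ \hline
\ell\ge3\text{ inert} & \ell & \ell^2-1 & 1/(\ell^2-1) & 1/(\ell-1) & \ell+1\\
\ell=2\text{ inert} & 2 & 15 & 1/12 & 1/2 & 6\\
\ell\ge5\text{ ramified} & 1 & \ell-1 & 1/(2\ell-2) & 1/(\ell-1) & 2\\
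\ell=3\text{ ramified} & 3 & 26 & 1/36 & 1/6 & 6\\
\ell=2,\ v(\Delta)=2 & 1 & 15 & 1/16 & 1/4 & 4\\
\ell=2,\ v(\Delta)=3 & 1 & 31 & 1/32 & 1/8 & 4
\end{array}
\]
In every row $i<j$. If $i<Q$, then Lemma~\ref{lem:sym} gives $\nu<Q$, contrary to Lemma~\ref{lem:lower}. So $Q\le i$. This proves the claim unless $Q=\ell\ge7$ is inert.

In this last case $i$ is even, because $u_0$ is an even function. Thus $i=\ell+1$, and the two lemmas give $\nu=\ell$. So \eqref{eq:res} holds.

We now apply Lemma~\ref{lem:sym} to a second rotation $\eps=\gamma/\bar\gamma$, where $\gamma$ generates $(\cO_K/\ell)^\times$. Its residue has order $\ell+1\ge8$. Take $f=Tg$ in \eqref{eq:sym}. Since $A'\equiv1\bmod T^\ell$, we obtain
\[
\Res_0\bigl(T^{-\ell}A\,(g\circ\phi)\,\tilde\omega\bigr)=c\Res_0\bigl(T^{-\ell}g\,\tilde\omega\bigr),\qquad g\in k[[T]].
\]
Substitute $\phi$ in the residue on the right. We have $\phi^*\tilde\omega\doteq\tilde\omega$, and $\phi^{-\ell}$ is a constant multiple of $T^{-\ell}$ modulo $k[[T]]$. So for some constant $c'$, the residue of $T^{-\ell}(A-c')g\,\tilde\omega$ vanishes for all $g$. This forces $A\equiv1\bmod T^\ell$, that is, $i\ge\ell$ for the new rotation.

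Modulo terms of order $\ell$, the series $x$ and $T_0$ are integral power series in each other. Hence the coefficients of $x,\dots,x^6$ in
\[
\log u_0=-\frac{s_2}{2}(\eps^2-1)x^2-\frac{g_2}{240}(\eps^4-1)x^4-\frac{g_3}{840}(\eps^6-1)x^6-\cdots
\]
lie in $\fm$. Here $s_2,g_2,g_3$ are the invariants of $\Gamma_0$. As $\eps^4-1$ and $\eps^6-1$ are units, we get $g_2,g_3\in\fm$. This contradicts good reduction.
\end{proof}

We can now conclude. Let $\Lambda$ be non-anomalous and suppose that $\G(h_n,\Lambda)$ is not a frame. If $d\le3$, then $d\mid60$. If $d\ge4$, then $\Gamma$ has CM by Proposition~\ref{pro:alg}, and Propositions~\ref{pro:split} and~\ref{pro:ss} give $d\mid60$ again. Thus $\delta=1+d/p=1+60/N$ with $N=60p/d\in\N$. This proves the first assertion of Theorem~\ref{thm:main}. \qed

\subsection{Hexagonal lattices}\label{sec:hex}
The second assertion follows from an obstruction by symmetry, in the spirit of \cite{BZZ,LN,Lem17}.

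\begin{proposition}
Let $q\in\{4,5,6\}$ and $n\equiv q-1\pmod 6$. If $\Lambda$ is hexagonal of density $q$, then $\G(h_n,\Lambda)$ is not a frame.
\end{proposition}

\begin{proof}
We have $\pi=q\alpha_\Gamma$. The operators $\chi_\Gamma(\gamma)^qW^\pi_\gamma$ fix $\theta_\Gamma^q$, so they form a representation of $\Gamma$. Put
\[
F=\sum_{\gamma\in\Gamma}\chi_\Gamma(\gamma)^q\,W_\gamma^\pi z^n .
\]
Then $F/\theta_\Gamma^q$ is elliptic with poles only on $\Gamma$. If $F\ne0$, its order at $0$ therefore lies in $\{0,\dots,q\}\setminus\{q-1\}$. On the other hand, $F(\eps z)=\eps^nF(z)$ for $\eps^6=1$, so this order is congruent to $q-1$ modulo $6$. Hence $F=0$, and Lemma~\ref{lem:dual} applies.
\end{proof}

Hexagonal lattices have algebraic shape. An integer that can replace $60$ in Theorem~\ref{thm:main} must therefore be divisible by $3$, $4$ and $5$. This completes the proof of the theorem.

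\subsection{Limits of the method}\label{sec:limits}
The proof gives more than Theorem~\ref{thm:main} states. For a non-anomalous lattice without CM, failure requires $q-p\le3$. For a CM lattice, no prime factor of $q-p$ can split in the CM field.

Two questions are not settled here. First, an anomalous lattice, should one exist, has no rotations to commensurable lattices that could play the role of $\eps$ in Lemma~\ref{lem:sym}. For such a lattice we only obtain $q-p\le n$. Second, the argument treats each prime power in $q-p$ separately. It determines the optimal modulus $60$, but it does not decide whether a divisor of $60$ larger than $5$ occurs as a value of $q-p$. We expect that none does.

\end{document}
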